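\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\tx}{{\tilde x}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\title{Multidimensional stability of detonation profiles in the ZND limit}
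\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zumbrun showed that, for small viscosity $\eps$, one-dimensional stability of a strong detonation reduces to that of the limiting ZND detonation and of the viscous Neumann shock. We prove a corresponding theorem for the reactive Navier--Stokes equations in any dimension, for all frequencies, under an explicit nondegeneracy condition on the ZND profile. A third scale now appears, at transverse wave numbers $|\xi|\sim\eps^{-1/2}$, and is governed by closed acoustic rays in the reaction zone. When the Neumann shock is stable, we determine the limiting growth rate uniformly in $\xi$. In particular, the high-frequency instabilities of Erpenbeck survive up to a cutoff $|\xi|\sim(\kappa_c/\eps)^{1/2}$, with $\kappa_c$ given by a quadrature.
\end{abstract}

\tableofcontents

\section{Introduction}

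A gas in $\R^d$, $d\ge2$, undergoing a one-step reaction is described in Eulerian coordinates by the reactive Navier--Stokes (rNS) equations
\begin{equation}\label{rNS}
\begin{aligned}
\rho_t+\dv(\rho u)&=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p&=\eps\dv\mathbb S,\\
(\rho e_{\rm tot})_t+\dv((\rho e_{\rm tot}+p)u)&=\eps\dv(\mathbb Su+\nu_2\nabla T)+q\rho\varphi(T)z,\\
(\rho z)_t+\dv(\rho zu)&=\eps\dv(\nu_3\nabla z)-\rho\varphi(T)z.
\end{aligned}
\end{equation}
Here $e_{\rm tot}=e+|u|^2/2$, $\mathbb S=\nu_1(\nabla u+\nabla u^T)+(\nu_0-2\nu_1)(\dv u)I$, $z$ is the mass fraction of reactant, $\varphi$ the reaction rate and $q$ the heat release. In the conserved variables $U\in\R^N$, $N=d+3$, we write \eqref{rNS} as
\[
U_t+\sum_j\partial_jF_j(U)=\eps\sum_{j,k}\partial_j(B_{jk}(U)\partial_kU)+R(U).
\]
The case $\eps=0$ is the Zeldovich--von Neumann--D\"oring (ZND) model.

In its own frame, a planar detonation is a steady solution depending only on $x=x_1$. For (ZND) it consists of a gas-dynamical shock, the Neumann shock, followed by a reaction zone. For small $\eps>0$ there is a nearby smooth profile $\bar U^\eps$, in which the discontinuity is replaced by a viscous shock layer \cite{GS,W}.

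Zumbrun \cite{Z1} proved that the one-dimensional spectrum of $\bar U^\eps$ splits as $\eps\to0$ into a bounded part, inherited from the ZND wave, and a part of size $1/\eps$, inherited from the shock layer. He left the multidimensional problem open. In particular, he asked what becomes of the instabilities at arbitrarily large transverse wave number found for (ZND) by Erpenbeck \cite{Er2}. We address both questions here.

\subsection{Assumptions}

\noindent{\bf (H)} $p$, $e$, $\nu_0,\dots,\nu_3$ are smooth functions of $(\rho,T)$, and $\varphi\ge0$ is smooth. Moreover $\nu_j,p_\rho,e_T>0$ and $\rho^2e_\rho=p-Tp_T$.

\smallskip
We put $\Gamma=p_T/(\rho e_T)$. The sound speed $c$ is then given by $c^2=p_\rho+\Gamma^2Te_T$.

\smallskip
\noindent{\bf (P1)} There is a steady ZND profile $\bar U^0(x)$ with velocity $(\bar u,0)$, $\bar u<0$. For $x>0$ it equals a constant state $U_+$ with $z=1$ and $|\bar u|>c$, near which $\varphi\equiv0$. At $x=0$ it jumps to a state $U_*$. On $x\le0$ it is smooth and tends to a state $U_-$ with $z=0$, and $|\bar u|<c$, $\varphi>0$ there, the limit included.

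\smallskip
\noindent{\bf (P2)} The shock $(U_*,U_+)$ has a viscous profile $\hat U(x/\eps)$, with $z\equiv1$, for \eqref{rNS} with $\varphi=0$. It satisfies the one-dimensional inviscid stability condition $\Delta_*(1,0)\ne0$, where $\Delta_*$ is its Lopatinski determinant \eqref{Lop}.

\smallskip
On $x\le0$ the ZND profile can be parametrized by $\bar z\in(0,1]$. Along it we define
\begin{equation}\label{ag}
a=c^2-\bar u^2,\qquad
g=\frac{q\,\Gamma^2\bar z\,(T\varphi'(T)-\varphi(T))}{2c^2},\qquad
\delta_0=\frac1{2\rho}\Big(\nu_0+\frac{\nu_2\Gamma^2T}{c^2}\Big).
\end{equation}
As we shall see, $g$ is the rate at which the reaction amplifies sound, and $\delta_0$ is the classical absorption coefficient.

Call $\omega>0$ a \emph{regular level} if $\omega^2$ is different from $a(0)$, $a(-\infty)$ and the critical values of $a$. A \emph{closed ray} is a bounded component $I$ of $\{x\le0:a(x)<\omega^2\}$ at a regular level. It is traversed back and forth by a sound wave whose ratio of frequency to transverse wave number is $\omega$. On $I$ set
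\begin{equation}\label{dt}
dt=\frac{2c\,\omega\,dx}{a\sqrt{\omega^2-a}},\qquad
\delta=\delta_0\,\frac{c^2\omega^2+3\bar u^2(\omega^2-a)}{a^2}.
\end{equation}
The period of the ray, and its logarithmic gain at damping $\kappa\ge0$, are
\begin{equation}\label{gain}
\cT(I)=\int_Idt,\qquad \Lambda(I,\kappa)=\log|\cR|+\int_I(g-\kappa\delta)\,dt .
\end{equation}
Here $\cR=1$ if $0\notin I$. Otherwise $\cR=\cR(\omega)$ is the reflection coefficient \eqref{refl} of the Neumann shock, which is defined whenever $\Delta_*$ does not vanish. Our nondegeneracy condition is as follows.

\smallskip
\noindent{\bf (ND)} As a function of $\bar z\in[0,1]$, $a$ has nonzero derivative at $0$ and $1$, and has nondegenerate critical points with distinct critical values. If $\omega^2>a(U_*)$ is a critical value, then $\cR(\omega)\ne0$.

\subsection{Main results}

Let $\zeta=(\lambda,\xi)\in\C\times\R^{d-1}$ be dual to time and the transverse variables, and let $\cP=\{\Re\lambda\ge0,\ \zeta\ne0\}$. Normal modes of the ZND wave, the viscous detonation and the viscous Neumann shock correspond to zeros of determinants $D_{ZND}$, $D^\eps_{rNS}$ and $D_{NS}$, defined and normalized in Sections \ref{sZND} and \ref{srNS}.

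A wave is \emph{weakly stable} if its determinant $D$ has no zero with $\Re\lambda>0$. It is \emph{strongly stable} if $|D(\zeta)|/|\zeta|$ has a positive lower bound on each bounded subset of $\cP$, and \emph{uniformly stable} if it has one on all of $\cP$. Strong stability of the Neumann shock implies $\Delta_*\ne0$ on $\cP$; see \cite{ZS} or Section \ref{sred}.

For $\gamma,\kappa\ge0$, consider the condition
\begin{equation}\label{A}
\text{there is $c_0>0$ such that }\ \Lambda(I,\kappa)-\gamma\cT(I)\le-c_0\int_I\bar z\,dt\ \text{ for all closed rays $I$.}
\end{equation}
The ZND wave is \emph{acoustically stable} if \eqref{A} holds with $\gamma=\kappa=0$. This is vacuously true when there are no closed rays, as for Erpenbeck's profiles of type D.

\begin{theorem}\label{main}
Assume (H), (P1), (P2).

(a) If $\bar U^\eps$ is weakly stable for a sequence $\eps\to0$, then the ZND wave and the viscous Neumann shock are weakly stable.

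\noindent Assume further that the viscous Neumann shock is strongly stable and that (ND) holds.

(b) If the ZND wave is strongly and acoustically stable, then it is uniformly stable, and $\bar U^\eps$ is strongly stable for all sufficiently small $\eps>0$.

(c) Weak stability of the ZND wave implies $\Lambda(I,0)\le0$ for every closed ray. If $a$ has no interior local minimum, and $g\ne0$ at its interior maximum if there is one, then uniform stability of the ZND wave implies acoustic stability.
\end{theorem}

The second theorem describes the unstable case. Let $\alpha_\eps(\xi)$ be the supremum of $0$ and the real parts of the zeros of $D^\eps_{rNS}(\cdot,\xi)$, and define $\alpha_0(\xi)$ likewise from $D_{ZND}$. Let $\Xi(\eps)$ be the supremum of $|\xi|$ over the zeros of $D^\eps_{rNS}$ in $\cP$. Finally, put
\[
\alpha_\infty(\kappa)=\sup_I\frac{\max(\Lambda(I,\kappa),0)}{\cT(I)},\qquad
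\kappa_c=\sup_I\frac{\max(\Lambda(I,0),0)}{\int_I\delta\,dt}.
\]
Empty suprema are taken to be $0$.

\begin{theorem}\label{growth}
Assume (H), (P1), (P2), (ND), and that the viscous Neumann shock is strongly stable. Then $\alpha_\infty$ and $\kappa_c$ are finite, $\alpha_0(\xi)\to\alpha_\infty(0)$ as $|\xi|\to\infty$, and, as $\eps\to0$,
\begin{gather}
\sup_{\xi\in\R^{d-1}}\big|\alpha_\eps(\xi)-\alpha_0(\xi)-\alpha_\infty(\eps|\xi|^2)+\alpha_\infty(0)\big|\to0,\label{composite}\\
\sup_\xi\alpha_\eps(\xi)\to\sup_\xi\alpha_0(\xi),\qquad \eps\,\Xi(\eps)^2\to\kappa_c .\label{cutoff}
\end{gather}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{growth}]
For each $\xi$, $D_{ZND}(\cdot,\xi)\not\equiv0$ by (P2) and Proposition \ref{pIIa}, and $D_{NS}(\cdot,\xi)\not\equiv0$ by Proposition \ref{pIIIb}. Hence (a) follows from Propositions \ref{pI} and \ref{pIIIa} and Hurwitz's theorem. Part (c) is contained in Propositions \ref{pexist} and \ref{puniform}.

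Now take zeros $\zeta_n\in\cP$ of $D^{\eps_n}_{rNS}$ with $\eps_n\to0$ and $|\zeta_n|\to\infty$. We allow $\eps_n=0$, meaning a zero of $D_{ZND}$ with $\Re\lambda_n>0$. By Propositions \ref{pIIIa} and \ref{pIIIb}, $\eps_n|\zeta_n|\to0$. By Proposition \ref{pIIa}, $\Re\lambda_n+\eps_n|\zeta_n|^2$ is bounded. By Proposition \ref{pIIb}, along a subsequence,
\begin{equation}\label{star}
|\xi_n|\to\infty,\quad \Re\lambda_n\to\gamma,\quad \eps_n|\xi_n|^2\to\kappa,\quad\text{and \eqref{A} fails at }(\gamma,\kappa).
\end{equation}
Acoustic stability implies \eqref{A} for all $\gamma,\kappa\ge0$, so it confines the zeros to a bounded set. On that set Proposition \ref{pI} applies, and this gives strong stability of $\bar U^\eps$. Uniform stability of the ZND wave follows from Propositions \ref{pIIa} and \ref{pIIb} with $\eps=0$ and the continuity of $|D_{ZND}|$ on $\cP$. This proves (b).

Real parts of zeros of $D_{ZND}$ are bounded, by Proposition \ref{pIIa}, so $\alpha_\infty(0)<\infty$ by Proposition \ref{pexist}. Since $\delta$ is bounded above and below by positive constants, $\kappa_c<\infty$, and $\alpha_\infty$ is Lipschitz, nonincreasing, and positive exactly for $\kappa<\kappa_c$. Condition \eqref{A} holds if $\gamma>\alpha_\infty(\kappa)$ or $\kappa>\kappa_c$.

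Let $\eps_n\ge0$ tend to $0$. If $\xi_n\to\xi$, the relevant zeros are bounded by \eqref{star}, and Proposition \ref{pI} gives $\alpha_{\eps_n}(\xi_n)\to\alpha_0(\xi)$. If $|\xi_n|\to\infty$ and $\eps_n|\xi_n|^2\to\kappa\in[0,\infty]$, then $\alpha_{\eps_n}(\xi_n)\to\alpha_\infty(\kappa)$, where $\alpha_\infty(\infty)=0$. Here the upper bound comes from \eqref{star} and the lower bound from Proposition \ref{pexist}. These two limits, used also with $\eps_n=0$, give the limit of $\alpha_0$, \eqref{composite}, and the first half of \eqref{cutoff}. Lastly, \eqref{star} gives $\limsup\eps\Xi^2\le\kappa_c$, and Proposition \ref{pexist} produces unstable modes at each $\kappa<\kappa_c$.
\end{proof}

For an ideal gas, $p=\Gamma\rho e$ and $e=c_vT$, condition (P2) holds by \cite{Gi,Ma1}. Since $m=\rho|\bar u|$ and $\Pi=p+\rho\bar u^2$ are constant along the profile,
\[
a=(1+\Gamma)\Pi|\bar u|/m-(2+\Gamma)\bar u^2
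\]
is a concave parabola in $|\bar u|$. Moreover $d\bar u/d\bar z\ne0$ when $q\ne0$. Thus $a$ has no interior minimum, and we obtain the following.

\begin{corollary}\label{ideal}
Consider a wave satisfying (H), (P1) in an ideal gas, with $q\ne0$ and a strongly stable viscous Neumann shock. Suppose that the vertex of the parabola is not at $\bar z=0$ or $1$, and that, if it lies between them, $\cR\ne0$ at its level and $T\varphi'\ne\varphi$ there. If the ZND wave is uniformly stable, then $\bar U^\eps$ is strongly stable for all small $\eps$. If the ZND wave has a mode with $\Re\lambda>0$, then so does $\bar U^\eps$ for all small $\eps$.
\end{corollary}

\subsection{Discussion and open problems}

The division into frequency regions and the matching at bounded frequencies follow the plan of \cite{Z1}. Low-frequency multidimensional stability was compared for (ZND) and (rNS) by Jenssen, Lyng and Williams \cite{JLW}. Stability of the viscous Neumann shock remains a hypothesis, as in \cite{Z1}. For ideal gases it is supported in several dimensions by the computations of \cite{HLZ}; a proof for strong shocks in one dimension is in \cite{Hu}.

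For the inviscid problem, Lafitte, Williams and Zumbrun proved Erpenbeck's instability theorem \cite{LWZ1} and high-frequency stability of type D profiles \cite{LWZ2}. They used analytic coefficients, an exact reduction to a second-order equation, and Airy and Bessel asymptotics. They noted that such estimates would be needed for the multidimensional inviscid limit; see also the survey \cite{Z2}. We use the same second-order equation, but only approximately, and we follow energy fluxes in place of phases. This requires no analyticity, accommodates viscosity, and allows any number of turning points.

Acoustic rays in a reaction zone go back to \cite{BS,Ma2}, and amplification of sound by an exothermic reaction to work such as \cite{Cl}. The argument by contradiction with limiting measures is borrowed from semiclassical analysis \cite{Le,Bu}. The same is true of the multiplier $F$ of Section \ref{sII} (see \cite{Da}) and of the auxiliary problem in Proposition \ref{pexist} (see \cite{SZ}).

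The results fall short of an unconditional equivalence. As in \cite{Z1}, there is a gap between weak and strong stability, and it now includes rays of zero gain. We do not know whether uniform ZND stability suffices when (ND) or the conditions in Theorem \ref{main}(c) fail. We treat the physical one-step equations and not the abstract class of \cite{Z1}. Finally, all statements are spectral; nonlinear stability in several dimensions is not addressed.

\section{The Evans--Lopatinski determinant for (ZND)}\label{sZND}

Write $A_j=dF_j$, $E=dR$ and $[f]=f(U_+)-f(U_*)$. Sums involving $\xi_j$ run over $2\le j\le d$. The symmetry $(\lambda,\xi)\mapsto(\bar\lambda,-\xi)$ lets us assume $\Im\lambda\ge0$. The letters $C$, $c_0$ denote positive constants that may change from line to line.

\subsection{The stability determinant}

When the front is eliminated from the interior equations \cite{JLW}, a normal mode $W$ vanishes on $x>0$, and $Z=A_1W$ satisfies
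\begin{equation}\label{zndeig}
Z'=\cH^0Z\quad(x\le0),\qquad \cH^0=\Big(E-\lambda-i\sum\xi_jA_j\Big)A_1^{-1},
\end{equation}
with $Z(0)$ a multiple of
\begin{equation}\label{b}
b(\zeta)=b_*(\zeta)+R(U_*),\qquad b_*(\zeta)=\lambda[U]+i\sum\xi_j[F_j].
\end{equation}
For $\Re\lambda>0$, the limit of $\cH^0$ at $-\infty$ has exactly one eigenvalue of negative real part. The dual equation $\tilde Z'=-\tilde Z\cH^0$ for row vectors therefore has a solution $\tilde Z^0$ decaying at $-\infty$, unique up to a factor. The decaying solutions of \eqref{zndeig} are those annihilated by $\tilde Z^0$.

\begin{definition}[\cite{Er1,JLW}]
$D_{ZND}(\zeta)=\tilde Z^0(0)\,b(\zeta)/|\tilde Z^0(0)|$.
\end{definition}

Only the modulus of $D_{ZND}$ matters. It extends continuously to $\cP$, as shown in Section \ref{sI}.

\subsection{Sound waves and the reflection coefficient}

At a subsonic state, $H_0=-(\lambda+i\sum\xi_jA_j)A_1^{-1}$ has the convective eigenvalue $\mu_c$, of multiplicity $N-2$, and two acoustic eigenvalues $\mu_\pm$:
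\begin{equation}\label{mu}
\mu_c=-\lambda/\bar u,\qquad \mu_\pm=\big(\bar u\lambda\pm c\sqrt{\lambda^2+a|\xi|^2}\big)/a .
\end{equation}
For $\Re\lambda>0$ only $\mu_-$ has negative real part. On $\cP$ we have $\mu_-\ne\mu_c$, and $\mu_-$ is geometrically simple, so its left eigenline is continuous. With $l_-$ a unit vector in this line at $U_*$, put
\begin{equation}\label{Lop}
\Delta_*(\zeta)=l_-\,b_*(\zeta).
\end{equation}

For $\Re\lambda=0$, $\mu_c$ is semisimple and differs from both $\mu_\pm$. Let $\lambda=i\tau$ and $s^2=\tau^2-a|\xi|^2>0$. Then $\mu_\pm=ik_\pm$. The sound waves with wave vectors $K_\pm=(k_\pm,\xi)$ have Doppler-shifted frequencies and normal group velocities
\[
\Omega_\pm=\tau+\bar uk_\pm=c|K_\pm|=c(c\tau\pm\bar us)/a,\qquad v_\pm=\mp cs/\Omega_\pm .
\]
Thus the ``$-$'' wave runs toward the shock. It is the slower of the two and has the larger $|K|$. Moreover
\begin{equation}\label{sums}
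\sum_\pm\frac1{|v_\pm|}=\frac{2c\tau}{as},\qquad
\sum_\pm\frac{|K_\pm|^2}{|v_\pm|}=\frac{2c\tau}{as}\cdot\frac{c^2\tau^2+3\bar u^2s^2}{a^2},
\end{equation}
which is the origin of \eqref{dt}, with $\omega=\tau/|\xi|$.

At $U_*$, expand $b_*$ in eigenvectors $Z$ of $H_0$. Let $p_\pm$ be the pressure perturbations of $A_1^{-1}Z$ for the two acoustic components. Then $p_-\ne0$ if $\Delta_*\ne0$, and we define
\begin{equation}\label{refl}
\cR(\omega)=\frac{p_+/\Omega_+}{p_-/\Omega_-}.
\end{equation}

\begin{lemma}\label{action}
For a geometric-optics solution of \eqref{zndeig} on either acoustic branch, with leading pressure amplitude $p$, let $\mathcal E=|p|^2/(\rho c^2)$. The flux $v\mathcal E/\Omega=\mp s|p/\Omega|^2/(\rho c)$ satisfies $(v\mathcal E/\Omega)'=2g\,\mathcal E/\Omega$.
\end{lemma}

\begin{proof}
Let $S$ be the entropy and $D_t$ the material derivative, and regard thermodynamic quantities as functions of $(\rho,S)$. The equations are
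\[
D_tp+\rho c^2\dv u=\mathcal Q:=p_S\,q\varphi z/T,\quad D_tu+\nabla p/\rho=0,\quad D_tS=q\varphi z/T,\quad D_tz=-\varphi z.
\]
On an acoustic branch the perturbations of $S$ and $z$ vanish to leading order. The transport equation is found by pairing the first two linearized equations with $(p/(\rho c^2),\rho u)$. The two terms containing the background pressure gradient cancel. Using $(\rho\bar u)'=0$, the real part is
\[
(v\mathcal E)'=\mathcal E\Big(\frac{\mathcal Q_\rho}{c^2}-\frac{\bar uc'}c+\frac{2\bar u\rho'c_\rho}c-\frac{\bar u'k^2}{|K|^2}\Big).
\]
Differentiation of the dispersion relation gives $v\Omega'/\Omega=\bar uc'/c-\bar u'k^2/|K|^2$. Hence $(v\mathcal E/\Omega)'$ equals $\mathcal E/\Omega$ times $\mathcal Q_\rho/c^2-2\bar uS'c_S/c$. Since $\bar uS'=q\varphi\bar z/T$, $p_{\rho S}=2cc_S$, $p_S=\rho\Gamma T$ and $T_\rho=\Gamma T/\rho$, this factor is $2g$.
\end{proof}

\section{The Evans determinant for (rNS)}\label{srNS}

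We use the fast variables $\tx=x/\eps$, $\tilde\zeta=(\tilde\lambda,\tilde\xi)=\eps\zeta$, and put $\varrho=\eps+|\tilde\zeta|$.

\subsection{The profiles}

The next lemma is the construction of \cite{GS}, in the form that we need. Functions on slow manifolds are $C^k$, with $k$ fixed and large.

\begin{lemma}\label{profiles}
There are $\theta>0$, functions $\cU(y,\eps)$ and $\vartheta(y,\eps)>0$ defined for $y$ near $[0,1]$ and small $\eps\ge0$, and profiles $\bar U^\eps$ with the following properties. The curve $\cU(\cdot,0)$ is the ZND profile parametrized by $\bar z$, and $\cU(0,\eps)=U_-$. For a solution $y=y^\eps(x)$ of $y'=y\vartheta(y,\eps)$ with $y^\eps(0)=1+O(\eps)$,
\[
\bar U^\eps=U_++O(e^{-4\theta\tx})\ \ (\tx\ge0),\qquad
\bar U^\eps=\cU(y^\eps,\eps)+O(e^{4\theta\tx})\ \ (\tx\le0),
\]
and $\bar U^\eps-\hat U=O(\eps(1+|\tx|))$. The estimates also hold for the first two $\tx$-derivatives.
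\end{lemma}

\begin{proof}
Let $\rho u=-m$, and let $-my$ be the total flux of reactant. With constants $\Pi,\Pi_1$, the steady equations are
\begin{gather*}
\nu_0u_\tx=-mu+p-\Pi,\qquad \nu_2T_\tx=-me+\tfrac12mu^2+\Pi u-mqy+\Pi_1,\\
\nu_3z_\tx=m(y-z),\qquad y_\tx=\eps\varphi z/|u|.
\end{gather*}
At $\eps=0$ the ZND profile is a curve of equilibria, with $z=y$. At an equilibrium, the Jacobian of the first two equations in $(u,T)$ is
\[
\diag(\nu_0,\nu_2)^{-1}\begin{pmatrix}\rho u(1-p_\rho/u^2)&p_T\\ Tp_T&\rho ue_T\end{pmatrix},
\]
with determinant $\rho^2e_T(u^2-c^2)/(\nu_0\nu_2)$. So the ZND curve is normally hyperbolic with one unstable direction, while $U_+$ attracts in all three fast directions.

Lemma \ref{fenichel} gives an invariant curve $\cU(\cdot,\eps)$, which contains the equilibrium $U_-$. On it $z$ vanishes at $y=0$ and $\partial_yz=1+O(\eps)$, so the slow flow has the stated form. At $\eps=0$, the unstable fiber over $y=1$ contains $\hat U$. It enters a neighborhood of $U_+$ in which, for every $\eps$, $y$ is conserved and orbits with $y=1$ tend to $U_+$. By the Implicit Function Theorem, the fiber over a point $y=1+O(\eps)$ contains an orbit entering this neighborhood with $y=1$. The estimates follow from the exponential contraction of the fibers and their smooth dependence on $(y,\eps)$.
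\end{proof}

\subsection{Expression as a first-order system}

Let $W$ be a perturbation of $U$, and $W_2\in\C^{N-1}$ the corresponding perturbation of $(u,T,z)$. Let $Y_j$ be the linearization of the total flux $F_j-\sum_kB_{jk}\partial_kU$ in fast variables, and put $Y=Y_1$. The eigenvalue equation is
\begin{equation}\label{Yeq}
Y_\tx=(\eps E-\tilde\lambda)W-i\sum\tilde\xi_jY_j .
\end{equation}
Since $\bar u\ne0$, the first component of $Y$ and $W_2$ determine $W$. The other components of $Y$ then determine $\partial_\tx W_2$. We obtain for $\cW=(Y,W_2)\in\C^{2N-1}$ a system
\begin{equation}\label{first}
\cW_\tx=\cG\cW,\qquad \cG|_{\varrho=0}=\begin{pmatrix}0&0\\ \ell&\mathcal N\end{pmatrix}.
\end{equation}
The matrix $\cG$ is smooth in $(\bar U^\eps,\bar U^\eps_\tx)$ and polynomial in $(\eps,\tilde\zeta)$. At a constant state, $\mathcal N$ is the Jacobian of the fast equations above, with additional eigenvalues $-m/\nu_1$ for the transverse velocities. It is hyperbolic, with one unstable eigenvalue on the ZND curve and none at $U_+$.

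\subsection{The stability determinant}

At a constant state with $\varphi=0$, every plane wave with real wave vector $K\ne0$ has $\Re\lambda<0$. Indeed, if $\Re\lambda\ge0$, the energy identity forces $W_2=0$, and then the momentum equation forces the density perturbation to vanish. So for $\tilde\zeta\in\cP$ the frozen matrix $\cG$ has no imaginary eigenvalue.

The same holds at $U_-$ with the reaction included, since the $z$-equation then decouples and only gains damping. Counting at small real $\tilde\lambda$ shows that there are $N$ unstable and $N-1$ stable eigenvalues, at $U_+$ and along the ZND curve alike.

\begin{definition}
For $\zeta\in\cP$, $D^\eps_{rNS}(\zeta)$ is the determinant formed from orthonormal bases of the spaces of values at $\tx=0$ of solutions of \eqref{first} that decay at $-\infty$ and at $+\infty$. The function $D_{NS}(\tilde\zeta)$ is defined in the same way with $\eps=0$ in \eqref{Yeq} and with profile $\hat U$.
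\end{definition}

\section{Fast vs.\ slow coordinates}\label{sred}

For small $\varrho$ we now replace the shock layer by a boundary condition.

\subsection{The slow system}

Let $\cG_{\rm out}(y;\eps,\tilde\zeta)$ be $\cG$ evaluated on $\cU(y^\eps,\eps)$, with blocks $\cG_{ij}$. A graph $W_2=\Phi Y$ is invariant for $\cG_{\rm out}$ if
\[
\Phi_\tx=\cG_{21}+\cG_{22}\Phi-\Phi\cG_{11}-\Phi\cG_{12}\Phi,\qquad y_\tx=\eps y\vartheta .
\]
At $\varrho=0$ this system has the normally hyperbolic curve of equilibria $\Phi=-\mathcal N^{-1}\ell$. Lemma \ref{fenichel} gives an invariant curve $\Phi(y;\eps,\tilde\zeta)$. After cutting off $\vartheta$ away from $[0,1]$, $\Phi$ is the unique nearby bounded solution and is obtained by contraction, so it is analytic in $\tilde\zeta$. Where $y$ is stationary, that is, for $y=0$ or $\eps=0$, its graph is the slow spectral subspace of $\cG_{\rm out}$.

Put $\mathbf H=\cG_{11}+\cG_{12}\Phi$. On the graph, $Y_j=A_jW+O(\varrho|W|)$, so \eqref{Yeq} gives
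\[
\mathbf H(y;\eps,\tilde\zeta)=\Big(\eps E-\tilde\lambda-i\sum\tilde\xi_jA_j\Big)A_1^{-1}+O(\varrho^2).
\]
In the variable $x$, the flow on the graph is the \emph{slow system}
\begin{equation}\label{slow}
Z'=\cH^\eps Z\quad(x\le0),\qquad \cH^\eps=\eps^{-1}\mathbf H(y^\eps(x);\eps,\eps\zeta).
\end{equation}
It extends to $\eps=0$, where it is \eqref{zndeig}.

At $y=0$, $\cH^\eps$ is block triangular. One diagonal block is the slow block of the nonreacting gas at $U_-$. The other is a scalar $\mu_z$ with $\Re\mu_z>0$. For $\zeta\in\cP$ and $\eps+\Re\lambda>0$ there is thus exactly one eigenvalue of negative real part, and a decaying dual solution $\tilde Z^\eps$ as in Section \ref{sZND}.

\subsection{The boundary condition}

\begin{proposition}\label{reduce}
For $\eps>0$ and $\varrho$ small there is a vector $b^\eps(\zeta)$, analytic in $\zeta$, such that
\begin{equation}\label{beps}
b^\eps(\zeta)=b(\zeta)+O\big(\eps(1+|\zeta|^2)\big),
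\end{equation}
and, uniformly for $\zeta\in\cP$,
\[
C^{-1}\eps|\Delta^\eps|\le|D^\eps_{rNS}|\le C\eps|\Delta^\eps|,\qquad
\Delta^\eps(\zeta):=\tilde Z^\eps(0)\,b^\eps(\zeta)/|\tilde Z^\eps(0)|.
\]
At $\zeta=0$, the solution of \eqref{slow} with $Z(0)=b^\eps(0)$ decays exponentially at $-\infty$.
\end{proposition}

\begin{proof}
Decrease $\theta$ so that the spectrum of $\mathcal N$ has $|\Re\mu|\ge4\theta$, on the ZND curve and at $U_+$. By Lemma \ref{dich}, $\cG\pm2\theta$ have exponential dichotomies on both half-lines, uniformly for small $\varrho$. The solutions that are $O(e^{-2\theta\tx})$ form spaces $\mathcal S^+$ of dimension $N-1$ on $\tx\ge0$ and $\mathcal S^-$ of dimension $N+1$ on $\tx\le0$. On $\tx\le0$, one dimension consists of solutions that are $O(e^{2\theta\tx})$.

For $Z_0\in\C^N$, let $Z$ be the slow solution with $Z(0)=Z_0$, and put $\cZ=(Z,\Phi Z)=O(e^{C\varrho|\tx|}|Z_0|)$. The function $\cW=\cV+1_{\tx<0}\cZ$ solves \eqref{first} on $\R$ exactly when $(\cV,Z_0)$ is in the kernel of
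\[
\mathcal L(\cV,Z_0)=\Big(\cV_\tx-\cG\cV-1_{\tx<0}(\cG-\cG_{\rm out})\cZ,\ \ \cV(0^+)-\cV(0^-)-\cZ(0)\Big).
\]
We measure $\cV$, $\cV_\tx$ and the first component of $\mathcal L$ in the supremum norm with weight $e^{2\theta|\tx|}$. Note that $\cG-\cG_{\rm out}=O(e^{4\theta\tx})$.

The dichotomies solve the differential equation on each half-line with uniform bounds. The free parameters are $Z_0$, an element of $\mathcal S^+$, and one rapidly decaying solution on the left. The $Y$-rows of $\cG$ and of $e^{-4\theta\tx}(\cG-\cG_{\rm out})$ are $O(\varrho)$. Integrating from $\pm\infty$, we see that the $Y$-component of $\cV(0^\pm)$ is $O(\varrho)$ times these parameters. In particular, $\mathcal S^+$ is parametrized by $W_2(0^+)$. As a function of $(W_2(0^+),Z_0)$, the jump is given by the uniformly invertible matrix
\[
\begin{pmatrix}O(\varrho)&-I+O(\varrho)\\ I&O(1)\end{pmatrix}.
\]
Hence $\mathcal L$ has a uniformly bounded right inverse and a one-dimensional kernel.

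Let $\cV^0=(0,\hat W_2')$ be the translation mode of the shock, where $\hat W_2'$ is the $\tx$-derivative of its $(u,T,z)$ component. This solves \eqref{first} at $\varrho=0$. By Lemma \ref{profiles}, $\mathcal L(\cV^0,0)=O(\varrho)$. So the kernel is spanned by $(\cV,Z_0)=(\cV^0,0)+O(\varrho)$. Normalizing by a fixed linear functional of $\cV(0^+)$ makes this element analytic in $\tilde\zeta$.

Integrating the $Y$-rows over both half-lines now gives $Z_0=-\int_\R(\cG\cV^0)_Y\,d\tx+O(\varrho^2)$. At $\varrho=0$ and on $\cV^0$, the quantities $W$, $Y_j$ and $EW$ are the $\tx$-derivatives of $\hat U$, of the total flux, and of $R(\hat U)$. By \eqref{Yeq},
\begin{equation}\label{Z0}
Z_0=b_*(\tilde\zeta)+\eps R(U_*)+O(\varrho^2).
\end{equation}
Set $b^\eps=Z_0/\eps$. This proves \eqref{beps}.

By a dimension count, each element of $\mathcal S^-$ has the form $\cZ+\cV$, and it decays exactly when $\tilde Z^\eps(0)Z_0=0$. The decaying solutions on the right are those in $\mathcal S^+$. We have shown that $\mathcal S^\pm$ are uniformly transversal and meet in the line spanned by the kernel element, whose size at $\tx=0$ is of order one. The functional $\tilde Z^\eps(0)Z_0/|\tilde Z^\eps(0)|$ on $\mathcal S^-$ has norm of order one, and its value on the kernel element is $\eps\Delta^\eps$. This gives the comparison with $D^\eps_{rNS}$.

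At $\zeta=0$ the kernel element is a multiple of the translation mode of $\bar U^\eps$. That mode decays exponentially, and therefore so does $Z$.
\end{proof}

We set $b^0=b$ and $\Delta^0=D_{ZND}$. The proof also applies with $\eps=0$ in fast variables. With Lemma \ref{frozen} below, \eqref{Z0} then shows that $|D_{NS}(\tilde\zeta)|$ is comparable to $|\Delta_*(\tilde\zeta)+o(|\tilde\zeta|)|$ near $0$. So strong stability of the shock implies $\Delta_*\ne0$ on $\cP$.

\subsection{Frozen coefficients}

Let $H(y;\hat\zeta,r)=r^{-1}\mathbf H(y;0,r\hat\zeta)$, where $\hat\zeta=(\hat\lambda,\hat\xi)$ and $\hat\lambda=\hat\gamma+i\hat\tau$. This matrix is smooth up to $r=0$, where it equals $H_0$.

\begin{lemma}\label{frozen}
Near a point with $\hat\gamma=r=0$ and $|\hat\zeta|=1$, $H$ is smoothly conjugate to $\diag(H_c,H_a)$, where
\[
H_c=-(\hat\lambda/\bar u)I+rM_c,\qquad H_a=\begin{pmatrix}\mu_0&1\\Q&\mu_0\end{pmatrix},
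\]
and the eigenvalues of $M_c$ at the base point are positive. For $\hat\gamma=r=0$, $\mu_0$ is imaginary and
\[
Q=V_0:=c^2(a|\hat\xi|^2-\hat\tau^2)/a^2 .
\]
Where $s^2=\hat\tau^2-a|\hat\xi|^2\ge0$, we have, up to errors $O((\hat\gamma+r)^2)$,
\begin{equation}\label{ImQ}
\Im Q=\frac{2c^2\hat\tau}{a^2}(\hat\gamma+r\hat\delta),\qquad \Re\mu_0\le0,\qquad
\hat\delta:=\delta_0\frac{c^2\hat\tau^2+3\bar u^2s^2}{a^2}.
\end{equation}
For $\hat\gamma\ge0$ and $r\to0^+$, the left eigenline of the eigenvalue of $H$ with negative real part converges to that of $\mu_-$, uniformly in $\hat\zeta$.
\end{lemma}

\begin{proof}
The splitting comes from \eqref{mu}. On the acoustic block, let $\pi Z$ be the pressure perturbation of $A_1^{-1}(\hat\lambda+\bar uH_a)^{-1}Z$, and let $\mu_0$ be half the trace. The functional $\pi$ vanishes on no eigenvector. Hence $\pi$ and $\pi(H_a-\mu_0)$ are coordinates, and in them $H_a$ has the stated form.

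To first order in $r$, plane waves are damped at the classical rates $rd_j|K|^2$. Here $d_j$ is $\delta_0$ for sound, $\nu_1/\rho$ for vorticity, $\nu_3/\rho$ for the reactant, and $\nu_2p_\rho/(\rho e_Tc^2)$ for entropy. A mode with group velocity $v\ne0$ therefore has, to first order,
\begin{equation}\label{shift}
\Re\mu=-(\hat\gamma+rd_j|K|^2)/v .
\end{equation}
With $v=\bar u$ this gives the claim on $M_c$. For $s>0$, the acoustic eigenvalues are $\mu_0\pm\sqrt Q$, with $\sqrt Q=ics/a$ at $\hat\gamma=r=0$. Then \eqref{sums} and \eqref{shift} give the formula for $\Im Q$. The inequality holds because the ``$-$'' wave is slower and has the larger $|K|$. Both statements concern derivatives of smooth functions, so they extend to $s=0$.

Finally, \eqref{mu} and \eqref{shift} show that the eigenvalue of negative real part tends to $\mu_-$. At $s=0$ this is because both acoustic eigenvalues do. Since $\mu_-$ is geometrically simple, the eigenlines converge.
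\end{proof}

\section{Region I: $|\zeta|\le C$}\label{sI}

\begin{proposition}\label{pI}
As $\eps\to0$, $|\Delta^\eps(\zeta)|/|\zeta|\to|D_{ZND}(\zeta)|/|\zeta|$ uniformly on bounded subsets of $\cP$. Near each point with $\Re\lambda>0$, $\Delta^\eps$ is a nonvanishing multiple of a function analytic in $\lambda$ and jointly continuous in $(\eps,\zeta)$ up to $\eps=0$.
\end{proposition}

\begin{proof}
For bounded complex $\zeta$, the matrix $\cH^\eps$ is analytic in $\zeta$ and continuous in $\eps\ge0$, and it converges at a uniform exponential rate as $x\to-\infty$. Let $P^\eps(x,\zeta)$ be a local conjugator from Lemma \ref{conj}. Then $\tilde Z^\eps(0)=l^\eps P^\eps(0,\zeta)^{-1}$, where $l^\eps$ is the left eigenvector of the limit matrix for its eigenvalue of negative real part.

The limit matrix is triangular. Its gas block is that of $|\zeta|H(0;\zeta/|\zeta|,\eps|\zeta|)$, and $\Re\mu_z\ge c_0$. By Lemma \ref{frozen}, the line of $l^\eps$, and hence that of $\tilde Z^\eps(0)$, is continuous in $(\eps,|\zeta|,\zeta/|\zeta|)$ up to $\eps=0$, $|\zeta|=0$ and $\Re\lambda=0$. It is analytic in $\lambda$ for $\Re\lambda>0$. With \eqref{beps}, this proves the proposition away from $\zeta=0$.

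Near $\zeta=0$, $\mu_z$ is a simple eigenvalue. Let $r_z$ be an analytic right eigenvector for it, and put $Z_z^\eps(\zeta)=P^\eps(0,\zeta)r_z$, so that $\tilde Z^\eps(0)Z^\eps_z=0$. At $\zeta=0$ the gas block vanishes, so the exponentially decaying solutions are those issuing from multiples of $Z_z^\eps(0)$. By Proposition \ref{reduce}, $b^\eps(0)=c^\eps Z^\eps_z(0)$, where $c^\eps$ converges as $\eps\to0$.

The functions $f^\eps=b^\eps-c^\eps Z_z^\eps$ are analytic near $0\in\C^d$, vanish at $0$, and converge uniformly. By Cauchy's estimates, $f^\eps/|\zeta|$ converges uniformly as well. Since $\Delta^\eps=\tilde Z^\eps(0)f^\eps/|\tilde Z^\eps(0)|$, we are done.
\end{proof}

\section{Region II: $1\ll|\zeta|\ll1/\eps$}\label{sII}

In this section we consider sequences $(\eps,\zeta)$, with the index suppressed, such that
\[
\eps\ge0,\qquad \zeta\in\cP,\qquad \eps+\Re\lambda>0,\qquad |\zeta|\to\infty,\qquad \eps|\zeta|\to0,\qquad \zeta/|\zeta|\to\hat\zeta_0 .
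\]
We pass to subsequences freely. For $w\in\C^2$ and $V=\Re Q$, we use the quadratic forms
\[
J=\Im(\bar w_1w_2),\qquad P=\Re(\bar w_1w_2),\qquad F=|w_2|^2-V|w_1|^2 .
\]
Along the constant-coefficient flow $\dot w_1=w_2$, $\dot w_2=Qw_1$, they satisfy
\begin{equation}\label{JPF}
\dot J=(\Im Q)|w_1|^2,\qquad \dot F=2(\Im Q)J,\qquad \dot P=|w_2|^2+V|w_1|^2 .
\end{equation}

\subsection{Case a: $\Re\lambda+\eps|\zeta|^2\to\infty$}

\begin{proposition}\label{pIIa}
If $\Re\lambda+\eps|\zeta|^2\to\infty$ and $\Delta_*(\hat\zeta_0)\ne0$, then $\liminf|\Delta^\eps(\zeta)|/|\zeta|>0$.
\end{proposition}

\begin{proof}
We use symmetrizers as in \cite{Kr,MZ}. Fix $\eta>0$. Near each point $(y_0,\hat\zeta_0,0)$ we construct a smooth Hermitian matrix $\Sigma$ such that $\Re(\Sigma H)\ge c_0(\hat\gamma+r)$ for $\hat\gamma,r\ge0$. At the base point it will have the further property that $\langle\Sigma Z,Z\rangle\ge0$ implies $|l_-Z|\le\eta|Z|$.

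We work block by block. Where the spectrum is off the imaginary axis, use a definite Lyapunov form. If $\hat\gamma_0=0$, use on $H_c$ a Lyapunov form for $M_c$, and use $\pm1$ on simple imaginary acoustic eigenvalues, by \eqref{shift}. Multiply the single negative entry by a large constant.

There remains the acoustic block at a point where $Q=0$. Near it, $\Im Q\ge c_0(\hat\gamma+r)$ and $|\Im Q|+|\Re\mu_0|\le C(\hat\gamma+r)$. Take the form $J-C_1F+C_2(\hat\gamma+r)P$. By \eqref{JPF}, its derivative is at least $c_0(\hat\gamma+r)|w|^2$, provided $C_2$ is large in terms of $C_1$ and the neighborhood is small. At the base point, $F=|w_2|^2$ and $l_-Z$ is a multiple of $w_2$. So a large $C_1$ gives the further property.

Patch these matrices with a partition of unity in $y$, using only the one based at $y_0=1$ near $y=1$. Since $\cH^\eps=|\zeta|H(y;\zeta/|\zeta|,\eps|\zeta|)+O(1)$, solutions of \eqref{slow} satisfy
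\[
\langle\Sigma Z,Z\rangle'\ge\big(c_0(\Re\lambda+\eps|\zeta|^2)-C\big)|Z|^2\ge0 .
\]
Thus $\langle\Sigma Z,Z\rangle\ge0$ at $x=0$ for every decaying solution. If $\Delta^\eps=o(|\zeta|)$, then $b^\eps/|\zeta|$ is within $o(1)$ of the decaying subspace, and it tends to $b_*(\hat\zeta_0)$ by \eqref{beps}. Hence $|\Delta_*(\hat\zeta_0)|\le C\eta$. As $\eta$ is arbitrary, this is a contradiction.
\end{proof}

\subsection{Case b: $\Re\lambda+\eps|\zeta|^2$ bounded}

For the rest of the section, assume (ND) and that $\Delta_*\ne0$ on $\cP$. Write
\[
\lambda=i\hat\tau/h+\lambda',\qquad \xi=\hat\xi/h,\qquad \eps=\sigma h^2,\qquad \hat\tau^2+|\hat\xi|^2=1,\qquad h\to0 .
\]
We may assume that $\hat\tau\ge0$, $\hat\xi$, $\lambda'$ and $\sigma$ converge. In limiting formulae the same letters denote the limits, and $\gamma=\Re\lambda'$, $\kappa=\sigma|\hat\xi|^2$, $\omega=\hat\tau/|\hat\xi|$. Put $\beta=|V_0|^{1/2}$.

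Let $(b_1,b_2)$ be the acoustic part of $b_*(i\hat\tau,\hat\xi)$ at $U_*$, in the coordinates of Lemma \ref{frozen}. The condition $\Delta_*\ne0$ says that $b_2\ne\sqrt{V_0}\,b_1$ at $x=0$, where $\sqrt{V_0}=i\beta$ if $V_0<0$. In the latter case,
\begin{equation}\label{bpm}
(b_1,b_2)=b_+(1,i\beta)+b_-(1,-i\beta),\qquad \cR=b_+/b_- .
\end{equation}

\subsubsection{Normal form}

\begin{lemma}\label{normal}
After a uniformly well-conditioned change of variables and multiplication by a scalar function equal to $1$ at $x=0$, both analytic in $\lambda'$, the dual slow system for $(w,\Theta)\in\C^2\times\C^{N-2}$ is
\begin{equation}\label{nf}
\begin{aligned}
hw'&=\begin{pmatrix}0&1\\Q&0\end{pmatrix}w+O(h^2y)(|w|+|\Theta|),\qquad Q=V+ihG,\\
\Theta'&=-\Theta\,(i\chi/h+M)+O(hy)(|w|+|\Theta|).
\end{aligned}
\end{equation}
Here $V$, $G$ and $\chi$ are real scalars. The functions $V$, $G$, $M$ converge in $C^1$ as functions of $y$. The limit of $V$ is $V_0$, and where $V_0\le0$ the limit of $G$ is
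\begin{equation}\label{G}
G_0=2c^2\hat\tau(\gamma+\sigma\hat\delta-g)/a^2 .
\end{equation}
If $V_0\le0$ at $y=0$, then at $y=0$ we have $G\ge0$, and the eigenvalues of $M$ have real part at least $-o(1)$. Finally, at $x=0$,
\begin{equation}\label{bc}
h\tilde Z\,b^\eps=w_1b_2-w_2b_1+o(|w|)+O(|\Theta|).
\end{equation}
\end{lemma}

\begin{proof}
Since $\mathbf H$ vanishes at $\varrho=0$, the matrix $h\cH^\eps$ is a smooth function of $(y,h,\hat\tau,\hat\xi,\lambda',\sigma)$, analytic in $\lambda'$, and
\[
h\cH^\eps=H(y;h\zeta,\sigma h)+hEA_1^{-1}+O(h^2).
\]
As in Lemma \ref{frozen}, conjugate it over the whole $y$-interval to a convective block $\mathbf K_c$ and an acoustic block in companion form. Since $y'=O(y)$, differentiating the conjugator produces an error $O(hy)$.

Commutators with the block-diagonal matrix span all off-diagonal blocks, because the two spectra are disjoint. Within the acoustic block they span a complement of the span of $I$ and $\big(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\big)$. A further conjugation by $I+O(hy)$ therefore absorbs the error into $\mathbf K_c$, $\mu_0$ and $Q$, up to $O(h^2y)$, without changing them at $y=0$.

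If $(\tilde Z_c,\tilde Z_1,\tilde Z_2)$ is a dual solution in these coordinates, set
\[
(\Theta,w_1,w_2)=e^{h^{-1}\int_0^x\mu_0}(\tilde Z_c,\tilde Z_2,-\tilde Z_1).
\]
This gives \eqref{nf}, with $i\chi+hM=\mathbf K_c-\mu_0$, and \eqref{bc} follows from \eqref{beps}.

At $y=0$, the quantities $Q$ and $\mu_0$ are those of Lemma \ref{frozen}, by triangularity, and $\mathbf K_c$ has spectrum in $\Re\mu>0$. The function $\Im Q$ vanishes when $\hat\gamma=r=0$, and by \eqref{ImQ} it increases in both variables. This and \eqref{ImQ} give the claims at $y=0$.

To identify $G_0$ where $V_0<0$, we compute the transport equations of geometric optics for \eqref{slow} in two ways. Let $A_\pm$ be the leading amplitudes of the first acoustic coordinate on the two branches. The companion form gives $(\log|A_+/A_-|^2)'=2G_0/\beta$. On the other hand, $|A_\pm|=|p_\pm/\Omega_\pm|$, so $|A_+/A_-|^2$ is the ratio of the two fluxes in Lemma \ref{action}. That lemma, \eqref{shift} and \eqref{sums} give
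\[
(\log|A_+/A_-|^2)'=\sum_\pm\frac{2(\gamma+\sigma\delta_0|K_\pm|^2-g)}{|v_\pm|}=\frac{4c\hat\tau}{as}(\gamma+\sigma\hat\delta-g).
\]
Since $\beta=cs/a$, this is \eqref{G}. It extends to $V_0=0$ by continuity in $\hat\tau$.
\end{proof}

When $\hat\xi\ne0$, the set $\{V_0<0\}$ is $\{a<\omega^2\}$, and $(G_0/\beta)\,dx=(\gamma+\kappa\delta-g)\,dt$ there. Hence, on a closed ray,
\begin{equation}\label{loop}
\Lambda(I,\kappa)-\gamma\cT(I)=\log|\cR|-\int_I\frac{G_0}\beta\,dx .
\end{equation}
From \eqref{nf} we also have, with errors $e_j=O(hy)|w|(|w|+|\Theta|)$,
\begin{equation}\label{ident}
J'=G|w_1|^2+e_1,\qquad F'=2GJ-V'|w_1|^2+e_2,\qquad hP'=|w_2|^2+V|w_1|^2+he_3 .
\end{equation}

\subsubsection{The far reaction zone}

\begin{lemma}\label{tail}
Let $(w,\Theta)$ correspond to $\tilde Z^\eps$, and put $n(x)=\int_{-\infty}^xy|w|^2$. There are $L$ and $C$ such that, for small $h$ and $x\le-L$,
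\begin{equation}\label{tailest}
n(x)\le C|w(x)|^2,\qquad |\Theta(x)|\le Ch|w(x)|.
\end{equation}
Moreover, on $x\le-L$:

(i) if $V_0<0$ at $y=0$, then $w=A_+(1,\sqrt Q)+A_-(1,-\sqrt Q)$, with $\sqrt Q=i\beta+o(1)$ and $|A_-|\le Cy|A_+|$;

(ii) if $V_0=0$ at $y=0$, then $J+C|F|+Ch|P|\ge0$.
\end{lemma}

\begin{proof}
Let $\theta_0=\min\vartheta$ and $\eta=\theta_0/4$, so that $y(X)\le y(x)e^{-\theta_0(x-X)}$ for $X\le x$. Choose the root with $\Re\sqrt Q>0$ at $y=0$. For fixed $h$, Lemma \ref{conj} shows that, as $x\to-\infty$,
\[
(w,\Theta)=e^{x\sqrt Q/h}\big((1,\sqrt Q,0)+O(e^{2\eta x})\big)
\]
up to a constant factor, with $Q$ evaluated at $y=0$. This justifies the integrations from $-\infty$ below.

Suppose first that $V_0\ne0$ at $y=0$. For large $L$, $\sqrt Q$ is smooth in $y$ and bounded away from zero on $x\le-L$, and $\Re\sqrt Q\ge-Chy$ there. Divide $(A_+,A_-,\Theta)$ by $\exp(h^{-1}\int^x\sqrt Q)$. The resulting system has diagonal blocks $0$, $-2\sqrt Q/h$ and $-(i\chi+\sqrt Q)/h-M$. The remaining terms are $O(y)$, and are $O(hy)$ in the $\Theta$-rows.

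The forward propagator of the diagonal part is bounded by $Ce^{\eta(x-X)}$. Indeed, if $V_0>0$, then $\Re\sqrt Q/h$ dominates $M$. If $V_0<0$, we use the spectral bound on $M$ at $y=0$, the boundedness of $M$, and the integrability of $y$. For large $L$, Duhamel's formula now shows that the rescaled solution is a multiple of $(1+O(y),O(y),O(hy))$. This gives (i), the bound on $\Theta$, and $|w(X)|\le C|w(x)|$ for $X\le x\le-L$. The bound on $n$ follows.

Suppose next that $V_0=0$ at $y=0$. The propagator for $\Theta$ is again bounded by $Ce^{\eta(x-X)}$, so
\begin{equation}\label{Theta}
|\Theta(x)|\le Ch\int_{-\infty}^xe^{\eta(x-X)}y|w|\,dX\le Ch\,n(x)^{1/2}.
\end{equation}
By (ND), $V'$ has a fixed sign $\varsigma$ for $x\le-L$, and $|V'|\ge c_0y$. Put $\psi=G|_{y=0}+y\ge y$. Then $|G|\le C\psi$, and $G+C_1|V'|\ge\psi$ for large $C_1$. Let
\[
\Sigma=J-C_1\varsigma F+C_2h\psi P .
\]
By \eqref{ident},
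\[
\Sigma'\ge\psi|w_1|^2-C\psi|w_1||w_2|+C_2\psi(|w_2|^2-|V||w_1|^2)-CC_2hy(|w|^2+|\Theta|^2),
\]
where $C$ does not depend on $C_2$. Choose $C_2$ large, and then $L$ so large that $C_2|V|\le1/4$ for $x\le-L$. For small $h$ we get $\Sigma'\ge\frac14y|w|^2-Chy|\Theta|^2$. Integration and \eqref{Theta} give $\Sigma(x)\ge n(x)/8$. This proves \eqref{tailest} and (ii).
\end{proof}

\subsubsection{The limiting fluxes}\label{sflux}

Suppose that $n(0)\le C$. By \eqref{tailest} and Gronwall's inequality, $\Theta=O(h)$ on compact sets. Averaging \eqref{tailest} over $[-L-1,-L]$ also gives
\begin{equation}\label{mass}
n(0)\le C\int_{-L-1}^0|w|^2dx .
\end{equation}
By \eqref{ident}, $J$ and $F$ are bounded in $BV$ on compact subsets of $(-\infty,0]$. We may assume that they converge pointwise, and that $|w_1|^2dx$ and $|w_2|^2dx$ converge to measures $\fm$ and $\fm_2$ on $(-\infty,0]$. In statements about the limit we drop the subscript from $V_0$ and $G_0$. Then
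\begin{equation}\label{limit}
dJ=G\fm,\qquad dF=2GJ\,dx-V'\fm,\qquad F\,dx=\fm_2-V\fm,\qquad \fm_2+V\fm=0 .
\end{equation}
At $x=0$, the differentials include the jumps $J(0)-J(0^-)$ and $F(0)-F(0^-)$. The last identity holds on $x<0$, and holds at $0$ as well if $w(0)$ is bounded.

On $\{V>0\}$ it follows that $\fm=\fm_2=0$ and $J=F=0$. On $\{V<0\}$ we have $\fm=F\,dx/(2\beta^2)$, and the \emph{fluxes} $j_\pm=F/(4\beta)\pm J/2$ satisfy
\begin{equation}\label{transport}
j_\pm\ge0,\qquad j_\pm'=\pm(G/\beta)j_\pm .
\end{equation}
If $w=A_+(1,i\beta)+A_-(1,-i\beta)$, then $j_\pm=\lim\beta|A_\pm|^2$.

At every zero $x_0$ of $V$ we have $F(x_0^\pm)=0$, because $F/|V|$ is locally integrable on $\{V<0\}$. Next we record the conditions at the ends of the components of $\{V<0\}$.

\smallskip
\emph{(1) A simple zero $x_0<0$.} Since $F$ has no jump, $\fm$ has no atom at $x_0$. So $J$ is continuous there, and it vanishes on one side. Since $1/\beta$ is integrable, $j_\pm$ have finite limits, and $j_+(x_0)=j_-(x_0)$.

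\smallskip
\emph{(2) Infinity.} If $V(-\infty)<0$, Lemma \ref{tail}(i) gives $j_-\le Cy^2j_+$. But $G\ge-Cy$, so by \eqref{transport} the ratio $j_+/j_-$ is bounded at $-\infty$ unless $j_-\equiv0$. Hence $j_-\equiv0$ on the unbounded component.

If $V(-\infty)=0$ and $V<0$ near $-\infty$, Lemma \ref{tail}(ii) gives $j_+-j_-+C\beta(j_++j_-)\ge0$. Hence either $j_-\equiv0$ or $\liminf_{x\to-\infty}j_+/j_-\ge1$.

\smallskip
\emph{(3) The shock.} Suppose that $\Delta^\eps=o(|\zeta|)$. By \eqref{bc},
\begin{equation}\label{bc2}
w_1b_2-w_2b_1=o(|w|)+O(h)\qquad\text{at }x=0 .
\end{equation}
If $V(0)<0$, then $F(0)$ bounds $|w(0)|^2$, and \eqref{bpm} gives $j_+(0)=|\cR|^2j_-(0)$.

If $V(0)>0$, write $w=A_+(1,\beta)+A_-(1,-\beta)$ near $0$. Then $h(|A_-|^2)'\le-c_0|A_-|^2+Ch^2(|w|^2+|\Theta|^2)$. Integrating from a starting point and averaging over that point gives $A_-(0)\to0$. Since $b_2\ne\beta b_1$, \eqref{bc2} gives $w(0)\to0$.

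If $V(0)=0$, then $b_2\ne0$, so \eqref{bc2} and the bound on $F(0)$ show that $w(0)$ is bounded. In the limit,
\[
0\le|w_2(0)|^2=F(0)=-V'(0)\fm\{0\},\qquad -\Im(b_1/b_2)F(0)=J(0)=J(0^-)+G(0)\fm\{0\},
\]
and $V'(0)\ne0$ by (ND). If $V'(0)>0$, then $\fm\{0\}=0$ and $j_+(0^-)=j_-(0^-)$, as in (1). If $V'(0)<0$, then $J(0^-)=0$, and
\begin{equation}\label{glide}
\big(G(0)+|V'(0)|\Im(b_1/b_2)\big)\,\fm\{0\}=0 .
\end{equation}

\subsubsection{Exclusion of zeros}

\begin{proposition}\label{pIIb}
In Case b, suppose that $\hat\xi=0$ or that \eqref{A} holds at $(\gamma,\kappa)$. Then $\liminf|\Delta^\eps(\zeta)|/|\zeta|>0$.
\end{proposition}

\begin{proof}
Suppose that $\Delta^\eps=o(|\zeta|)$, and normalize $n(0)=1$. By \eqref{mass} and \eqref{limit}, $\fm\ne0$. We shall show that $\fm=0$. If $\hat\xi=0$, then $V<0$ everywhere, and (2), (3) give $j_\pm\equiv0$. So assume \eqref{A}. By (ND), $V$ has finitely many zeros.

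\emph{Critical zeros.} Suppose that $V(x_0)=V'(x_0)=0$. If $x_0$ is a minimum of $a$, the closed rays at slightly higher levels shrink to $x_0$. If it is a maximum, take the closed rays at slightly lower levels that lie immediately to the right of $x_0$. By (ND), their periods diverge, the divergence occurs only at $x_0$, and $\log|\cR|$ stays bounded. In either case, dividing \eqref{A} by $\cT$ and passing to the limit gives $G(x_0)>0$.

At a maximum, $\int G/\beta$ diverges on each side of $x_0$. To the right, \eqref{transport} shows that $j_+\to0$ as $x\downarrow x_0$, while $j_-\to\infty$ unless $j_-\equiv0$. Since $J=j_+-j_-$ is bounded, $j_-\equiv0$ on the component to the right. Likewise $j_+\equiv0$ on the component to the left, where $j_-\to0$ as $x\uparrow x_0$. Thus $J(x_0^\pm)=0$, as is trivially true at a minimum. Then $dJ=G\fm$ gives $\fm\{x_0\}=0$.

\emph{An atom at the shock.} Suppose that $V(0)=0$ and $V'(0)<0$. At slightly higher levels there are short closed rays ending at $0$. Let $\beta_0\to0$ be the value of $\beta(0)$ on them. By \eqref{bpm},
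\[
\log|\cR|=-2\beta_0\Im(b_1/b_2)+o(\beta_0),\qquad \int_I\frac G\beta\,dx=\frac{2\beta_0G(0)}{|V'(0)|}+o(\beta_0),
\]
and $\int_I\bar z\,dt\ge c_0\beta_0$. By \eqref{A} and \eqref{loop}, the first factor in \eqref{glide} is positive. So $\fm\{0\}=0$.

\emph{Components of $\{V<0\}$.} Let $I$ be one of these. At its right end, either $j_+\equiv0$ or $j_+=|\cR|^2j_-$, with $\cR=1$ at a simple zero of $V$. So $j_-\equiv0$ implies $j_+\equiv0$.

Suppose that $j_-\not\equiv0$. Then the left end of $I$ is a simple zero, or is $-\infty$ with $V(-\infty)=0$, and $\liminf j_+/j_-\ge1$ there. In particular $j_+\not\equiv0$, so the right end is not critical. By \eqref{transport},
\[
\log|\cR|-\int_I(G/\beta)\,dx\ge0 .
\]
If $I$ is unbounded and $\gamma+\kappa>0$, this is absurd, since the integral is $+\infty$.

Otherwise $I$ is the limit of closed rays at regular levels increasing to $\omega$, and the integrals of $G/\beta$ and $\bar z\,dt$ converge to those over $I$. For unbounded $I$, this is because $g=O(\bar z)$ and, in the variable $\bar z$, the end $\bar z=0$ is a simple zero of $\omega^2-a$. Then \eqref{A} and \eqref{loop} make the displayed quantity negative, a contradiction.

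Hence $j_\pm\equiv0$ on every component and there are no atoms, so $\fm=0$.
\end{proof}

\subsubsection{Existence of zeros}

\begin{proposition}\label{pexist}
Let $I$ be a closed ray at level $\omega$ with $\Lambda(I,\kappa)>0$. If $|\xi|\to\infty$ and $\eps|\xi|^2\to\kappa$, with $\eps\ge0$, then $\Delta^\eps(\cdot,\xi)$ has zeros $\lambda=i\omega|\xi|+O(1)$ with $\Re\lambda\to\Lambda(I,\kappa)/\cT(I)$.
\end{proposition}

\begin{proof}
It suffices to find such zeros along a subsequence of any subsequence. Take $\hat\tau/|\hat\xi|=\omega$, and let $\lambda'$ range over compact subsets of $\{\Re\lambda'>0\}$. Let $I_1,\dots,I_k$ be the closed rays at level $\omega$, and choose interior points $x_i\in I_i$. At $x_i$ write $w=A_+(1,i\beta)+A_-(1,-i\beta)$.

Given $\phi\in\C^k$, we seek a piecewise solution of the dual system with the following properties. It is a multiple of $\tilde Z^\eps$ to the left of all the $x_i$, and satisfies $\tilde Z(0)b^\eps=0$. At each $x_i$, $A_+$ and $\Theta$ are continuous, and $A_-(x_i^+)=\phi_i$. This is a square linear system, whose $k+1$ unknowns are the multiple and the jumps of $A_-$. It depends analytically on $\lambda'$.

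We claim that $n(0)\le C|\phi|^2$ for small $h$. If not, normalize $n(0)=1$, so that $\phi\to0$. The analysis of Section \ref{sflux} applies on the intervals between the cuts, and $F$ controls $|w|^2$ near each cut. On $I_i$, $j_-$ vanishes to the right of $x_i$. The condition at the right end then gives $j_+\equiv0$, and the condition at the left end gives $j_-=0$ to the left of $x_i$. On an unbounded component the fluxes vanish by (2). Since the level is regular, this shows that $\fm=0$, contradicting \eqref{mass}.

The system is therefore uniquely solvable, and $f_h(\lambda')\phi=(A_-(x_i^-))_i$ defines a locally uniformly bounded analytic matrix. Take $\phi$ to be a coordinate vector and follow the fluxes once around each ray. By \eqref{transport} and \eqref{loop}, every limit $f$ of $f_h$ is diagonal, and
\[
|f_{ii}(\lambda')|=\exp\big(\Lambda(I_i,\kappa)-\cT(I_i)\Re\lambda'\big).
\]
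By analyticity, $f_{ii}$ is a unimodular constant times $\exp(\Lambda(I_i,\kappa)-\cT(I_i)\lambda')$.

So $\det(I-f)$ is not identically zero, and it has zeros on the line $\Re\lambda'=\Lambda(I,\kappa)/\cT(I)$. By Hurwitz's theorem, $\det(I-f_h)$ has zeros nearby. At such a zero, a nonzero fixed vector of $f_h$ gives a nontrivial solution without jumps. Thus $\Delta^\eps=0$.
\end{proof}

\begin{proposition}\label{puniform}
Suppose that $a$ has no interior local minimum, and that $g\ne0$ at its interior maximum if there is one. If the ZND wave is uniformly stable, then it is acoustically stable.
\end{proposition}

\begin{proof}
There is at most one closed ray $I$ at each level, and it ends at the shock. Take $\eps=0$ and $\Re\lambda'>0$, normalize $n(0)=1$, and impose no boundary condition. Since $V(0)<0$, $w(0)$ is bounded. The limit $\fm\ne0$ is carried by $I$, by (2).

By (1) and \eqref{transport}, the modulus of the analytic function $A_-(0)/A_+(0)$ tends to $\exp(\int_Ig\,dt-\cT\Re\lambda')$. As in the last proof, its limit takes every value $\varkappa$ with $0<|\varkappa|<\exp\int_Ig\,dt$.

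Let $\beta=\beta(0)$ and $w=(1+\varkappa,i\beta(1-\varkappa))$. Uniform stability, \eqref{bc} and \eqref{bpm} give
\[
2\beta|b_-|\,|1-\varkappa\cR|=|w_1b_2-w_2b_1|\ge c_0|w|\ge c_0'\beta .
\]
The constants do not depend on the level, since $(\hat\tau,\hat\xi)$ lies in a compact set. Also $2\beta|b_-|=|b_2-i\beta b_1|\le C$. Unless $\cR=0$, in which case $\Lambda=-\infty$, we may let $\varkappa\cR$ run through the interval $(0,e^{\Lambda(I,0)})$. We conclude that $\Lambda(I,0)\le-c_0\beta$.

By (ND), $\int_I\bar z\,dt\le C\beta$ for all closed rays, except those whose level is close to an interior maximum $a(x_0)$. For these, $\Lambda(I,0)/\cT(I)\to g(x_0)$. Hence $g(x_0)\le0$, and so $g(x_0)<0$. Thus \eqref{A} holds in all cases.
\end{proof}

\section{Region III: $|\zeta|\ge1/(C\eps)$}

\subsection{Convergence to $D_{NS}$}

\begin{proposition}\label{pIIIa}
As $\eps\to0$, $|D^\eps_{rNS}(\tilde\zeta/\eps)|\to|D_{NS}(\tilde\zeta)|$ uniformly on compact subsets of $\cP$. Locally in $\Re\tilde\lambda>0$, these determinants are nonvanishing multiples of functions that are analytic in $\tilde\lambda$ and converge uniformly.
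\end{proposition}

\begin{proof}
On a compact subset of $\cP$, the frozen matrices at $U_+$ and along the ZND curve are uniformly hyperbolic. By Lemmas \ref{profiles} and \ref{dich}, \eqref{first} has exponential dichotomies on both half-lines, uniformly in $\eps$. Its coefficients converge locally uniformly to those for the shock.

Decaying solutions of unit size at $\tx=0$ thus converge along subsequences to decaying solutions for the shock. Since the dimensions agree, the decaying subspaces converge. They are analytic in $\tilde\lambda$, and writing them locally as graphs over fixed subspaces gives convergent analytic bases.
\end{proof}

\subsection{Very high frequencies}

\begin{proposition}\label{pIIIb}
There is $C$, independent of small $\eps$, such that neither $D^\eps_{rNS}(\tilde\zeta/\eps)$ nor $D_{NS}(\tilde\zeta)$ vanishes for $\tilde\zeta\in\cP$, $|\tilde\zeta|\ge C$.
\end{proposition}

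\begin{proof}
This is an energy estimate of Kawashima--Goodman type; compare \cite{Z3}. Work in fast variables, with $\nabla=(\partial_\tx,i\tilde\xi)$ and $L^2$ norms. Let $W=(\rho,W_2)$, $W_2=(u,T,z)$, be an eigenfunction, and put $\mathsf Cu=\nabla\dv u-\Delta u$.

Pair the parabolic equations with $-\Delta W_2$. The cross terms between $\nabla\dv u$ and $\mathsf Cu$ are of lower order after an integration by parts. Since $\Re\tilde\lambda\ge0$, we get
\begin{equation}\label{par}
\|\nabla^2W_2\|\le C(\|\nabla\rho\|+\|W\|+\|\nabla W_2\|).
\end{equation}

Let $v=\nabla\rho+(\bar\rho^2/\nu_0)u$. Combining the momentum equation with the gradient of the mass equation eliminates $\nabla\dv u$:
\[
(\tilde\lambda+\bar u\partial_\tx)v+\frac{\bar\rho p_\rho}{\nu_0}v=-\frac{\bar\rho\nu_1}{\nu_0}\mathsf Cu+O\big(|\bar U_\tx||v|+|W|+|\nabla W_2|\big).
\]
Pair this with $\psi v$, where $\psi=|\bar u|^{-1}\exp(C_1\int_{-\infty}^\tx|\bar U_\tx|)$. The weight is bounded above and below uniformly in $\eps$, since the profiles have uniformly bounded variation.

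The transport term contributes $\frac12C_1\int\psi|\bar u||\bar U_\tx||v|^2$, which absorbs the first error term when $C_1$ is large. Since $\nabla\rho$ is curl-free, an integration by parts bounds the term in $\mathsf Cu$ by $C\|\nabla u\|(\|v\|+\|u\|+\|\nabla u\|)$. Hence $\|\nabla\rho\|\le C(\|W\|+\|\nabla W_2\|)$.

With \eqref{par} and interpolation, this gives $\|\nabla W\|+\|\nabla^2W_2\|\le C\|W\|$. So $|\tilde\xi|\le C$, and the eigenvalue equation then gives $|\tilde\lambda|\le C$.
\end{proof}

\appendix
\section{Asymptotic ODE theory}

We have used three standard results.

\begin{lemma}[Conjugation \cite{MZ}]\label{conj}
Suppose that $|A(x,p)-A_-(p)|\le Ce^{\theta x}$ for $x\le0$, where $A$ is continuous in $p$ with values in $L^\infty$, and analytic in some components of $p$. Then, locally in $p$, there is an invertible matrix $P(x,p)=I+O(e^{\theta x/2})$, with the same dependence on $p$, such that $W=PZ$ takes $W'=AW$ to $Z'=A_-Z$.
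\end{lemma}

\begin{lemma}[Slow variation and roughness \cite{Co}]\label{dich}
On a half-line, let $|A(x)|\le C$, let the eigenvalues of $A(x)$ satisfy $|\Re\mu|\ge\eta$, and let $|B(x)|\le Ce^{-\eta|x|}$. If $\sup|A'|$ is sufficiently small in terms of $C$ and $\eta$, then $W'=(A+B)W$ has an exponential dichotomy. Its ranks are those of the spectral splitting of $A$, and its constants depend only on $C$, $\eta$ and the dimension.
\end{lemma}

\begin{lemma}[Slow manifolds \cite{Fe}]\label{fenichel}
Let a sufficiently smooth vector field depending on a parameter $p$ have at $p=0$ a compact, normally hyperbolic curve of equilibria. For each $k$ and small $p$, the curve perturbs to a locally invariant curve, jointly $C^k$ in position and $p$, which contains all nearby equilibria. Its local unstable manifold is foliated by an invariant $C^k$ family of fibers. In backward time, an orbit on a fiber approaches the orbit of its base point at a uniform exponential rate, as long as the latter stays on the curve.
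\end{lemma}

\end{document}
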